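\documentclass[reqno,10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\arsinh}{\operatorname{arsinh}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fe}{\mathfrak e}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}

\begin{document}
\title{Conformal Classes without Constant $\sigma_k$-Curvature for Every $k\ge3$}
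\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k\ge3$ and every sufficiently large $n$, we construct a $k$-admissible metric on $\Sph^n$ whose conformal class contains no metric of constant $\sigma_k$-curvature. The metric is smooth outside one point, is of class $C^{\lfloor n/4\rfloor}$ on the whole sphere, and can be taken arbitrarily close to the round metric in that norm. The obstruction is a cubic term in a Kazdan--Warner identity, with coefficient proportional to $(k-1)(k-2)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When the background metric is deformed, a solution of a Yamabe-type equation may escape by concentrating at a point. For the scalar curvature and the $\sigma_2$-curvature, a variational principle ensures that some solution always remains. We prove that for every $k\ge3$ all solutions can be lost. This happens once the dimension is large and the metric is allowed one point at which it has many, but only finitely many, derivatives.

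\subsection{The classical Yamabe problem}

On a closed manifold every conformal class contains a metric of constant scalar curvature, by the work of Yamabe, Trudinger, Aubin and Schoen; see \cite{LP}. Outside the round class, the normalized solutions form a compact set when $n\le24$ \cite{KMS}. Compactness fails in higher dimensions. The first examples had finite differentiability \cite{AM,BeM}, and smooth ones were found later \cite{Br,BrM}. In all of them a minimizer is present, so existence is not at risk.

\subsection{The \texorpdfstring{$\sigma_k$}{sigma-k}-Yamabe problem}

Let
\[
 A_g=\frac1{n-2}\Bigl(\operatorname{Ric}_g-\frac{\Scal_g}{2(n-1)}g\Bigr),\qquad
 \Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}.
\]
A metric is \emph{$k$-admissible} if the eigenvalues of $g^{-1}A_g$ lie in $\Gamma_k$ everywhere. The $\sigma_k$-Yamabe problem, introduced by Viaclovsky \cite{V}, asks whether every $k$-admissible metric on a closed manifold is conformal to a metric $\hat g$ for which $\sigma_k(\hat g^{-1}A_{\hat g})$ is constant. For smooth metrics the answer is positive when $k=2$ \cite{CGY,GeW,STW}, when the metric is locally conformally flat \cite{GW2,LL1}, and when $k\ge n/2$ \cite{GV,TW,LN1}. For $k\ge3$ the equation is variational only in the locally conformally flat case \cite{BG}.

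Recent progress has come from blow-up analysis. With this application in view, Deng and Lu \cite{DL} expanded the $\Gamma_2$-Green function at its poles. For $k=2$, compactness holds when $n\le26$ \cite{DLWY} and fails when $n\ge27$ \cite{DLW}. Chen, Gao and Wu \cite{CGW1,CGW2} found the compactness threshold $N(k)$ for every $k\ge2$; for instance $N(3)=26$, and $N(k)=2k+7$ for $k\ge28$. They also proved existence for $n\le N(k)$. Li and Nguyen \cite{LN2} proved existence and compactness when $n\ge6$ and the Weyl tensor $W$ has no zero, and when $n\ge8$ and $W,\nabla W$ have no common zero. These works do not decide existence when $k\ge3$, $n>N(k)$, and $W$ vanishes to higher order somewhere.

\subsection{The main theorem and the threshold \texorpdfstring{$k=3$}{k=3}}

\begin{theorem}\label{thm:main}
There is an absolute constant $N_0$ with the following property. Let $k\ge3$, $n\ge N_0k$ and $m=\lfloor n/4\rfloor$. Every $C^m$ neighborhood of the round metric on $\Sph^n$ contains a metric $g$ such that:
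\begin{enumerate}
\item $g$ is $k$-admissible and is smooth outside one point;
\item no $C^2$ metric conformal to $g$ has constant $\sigma_k$-curvature.
\end{enumerate}
\end{theorem}

Thus, for each $k\ge3$ and each finite $m$, the $\sigma_k$-Yamabe problem has a negative answer for $C^m$ metrics in all large dimensions. We have not optimized $N_0$. The theorem makes no assertion about existence for $C^\infty$ metrics, and the present construction cannot reach them; the reason is given in Section~\ref{sec:architecture}. For smooth metrics it has the following consequence.

\begin{corollary}\label{cor:smooth}
For $k,n,m$ as above, there are smooth $k$-admissible metrics $g_j$ on $\Sph^n$, converging in $C^m$ to a $k$-admissible metric that is not conformally flat, with the following property. Each $g_j$ is conformal to a metric $u_j^{4/(n-2)}g_j$ with $\sigma_k=1$, and $\max u_j\to\infty$ for \emph{every} choice of such solutions.
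\end{corollary}

Several ideas come from earlier work. Perturbing the round metric and reducing to a function of the center and scale of a bubble goes back to \cite{AM,BeM,Br}. Our integral identities are of the type studied in \cite{GHL,GO}, and the first of them is used in \cite{CGW2}. The scalar curvature inequality is tested against the dilation mode in \cite{CGW1,LN2}, and radial barriers like ours appear in \cite{DL}. Replacing zeros of a vector field by infinitely many circles is the idea of the example of Jones and Yorke \cite{JY} and of Asimov's round handles \cite{As}.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and proves two integral identities. The metric is constructed in Section~\ref{sec:metric}. Sections~\ref{sec:balance} and~\ref{sec:one} show that any solution would consist of a single bubble of controlled size. Section~\ref{sec:obstruction} rules out such a bubble.

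\section{Formulation and analytic preliminaries}\label{sec:prelim}

\subsection{Conventions and the equation}

Throughout, $k\ge3$ and $n\ge N_0k$. All lower bounds imposed on $N_0$ are absolute. We consider sequences indexed by a parameter $R\to\infty$ and pass to subsequences freely. Constants $C,c>0$ may depend on $n$, $k$ and the sequence, but not on $R$.

The function $\cF=(\sigma_k/\binom nk)^{1/k}$ is increasing, concave and homogeneous of degree one on $\Gamma_k$. Hence it is superadditive and $\cF\le\sigma_1/n$. If $\hat g=e^{-2f}g$, then
\begin{equation}\label{eq:conf}
 A_{\hat g}=A_g+\nabla^2f+df\otimes df-\tfrac12|df|^2g.
\end{equation}
Let $g$ be $k$-admissible on $\Sph^n$, and let $\hat g$ have constant $\sigma_k$-curvature. At a minimum of $f$ we have $A_{\hat g}\ge A_g$. So the constant is positive, and $\hat g$ is $k$-admissible by connectedness. After scaling, $\cF(\hat g^{-1}A_{\hat g})=\frac12$. We call a $k$-admissible metric satisfying this equation a \emph{solution}. If $g\in C^m$, elliptic regularity shows that $C^2$ solutions are $C^{m-1}$.

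Put $B=\hat g^{-1}A_{\hat g}-\frac12I$. For a solution,
\begin{equation}\label{eq:poly}
 \sum_{j=1}^kc_j\sigma_j(B)=0,\qquad c_1=1,\quad c_2=\frac{2(k-1)}{n-1},\quad c_3=\frac{4(k-1)(k-2)}{(n-1)(n-2)},
\end{equation}
where $c_j=2^{j-1}\binom{n-j}{k-j}/\binom{n-1}{k-1}$. Moreover
\begin{equation}\label{eq:trB}
 \tr B\ge0,\qquad \tr B=\tfrac{c_2}2|B|^2+O(|B|^3)\quad\text{as }B\to0.
\end{equation}

\subsection{Round models}

Identify $\Sph^n$ with $\R^n\cup\{\infty\}$. For $z=(\xi,\lambda)\in\R^n\times(0,\infty)$ put
\[
 w=w_z=\frac{\lambda^2+|x-\xi|^2}{2\lambda},\qquad U=U_z=w^{-\frac{n-2}2},\qquad g_z=w^{-2}dx^2,\qquad o=(0,1).
\]
The metric $g_z$ is round. We write $\bar\nabla$, $\bar\Delta$ and $dV=w^{-n}dx$ for its connection, Laplacian and measure. The norms $\|\cdot\|_q$ refer to $dV$, and $\nabla$ without a metric is Euclidean. The kernel of $\bar\Delta+n$ is spanned by
\[
 \phi_0=1-\frac\lambda w=-\lambda\partial_\lambda\log w,\qquad
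 \phi_i=\frac{x_i-\xi_i}w=-\lambda\partial_{\xi_i}\log w\quad(1\le i\le n).
\]
The map $\phi=(\phi_0,\dots,\phi_n)$ is an isometry onto the unit sphere, and it sends $\infty$ to $e_0$. When $z$ varies, convergence of points, functions and measures is read through $\phi$. By scaling,
\begin{equation}\label{eq:up}
 \int\phi_0w^4\,dV=\frac4{n-4}\int w^4\,dV>0.
\end{equation}

Our background metrics have the form $g=e^h$ on $\R^n$, where $h$ is a trace-free symmetric matrix field. Thus $dv_g=dx$. We write conformal metrics as
\[
 \hat g=u^{\frac4{n-2}}g=e^{-2f}w^{-2}g,\qquad u=(1+v)U,
\]
and put $[f]=|f|+|\bar\nabla f|+|\bar\nabla^2f|$. The tensor $B$ of $w^{-2}g$ is
\begin{equation}\label{eq:barB}
 \bar B=w^2g^{-1}A_g+w\,g^{-1}\nabla_g^2w-\tfrac12\bigl(1+|dw|_g^2\bigr)I.
\end{equation}
Wherever $|h|+|\bar\nabla h|+[f]+|\bar B|\le\epsilon\le1$, formula \eqref{eq:conf} gives
\begin{equation}\label{eq:Blin}
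 B=\bar B+\bar\nabla^2f+fI+O\bigl(\epsilon(|\bar B|+[f])\bigr).
\end{equation}
For a solution, \eqref{eq:trB} then yields
\begin{equation}\label{eq:flin}
 (\bar\Delta+n)f=-\tr\bar B+O\bigl(\epsilon(|\bar B|+[f])\bigr).
\end{equation}

\subsection{Local estimates and blow-up}

We use two known results.

\begin{proposition}\label{prop:known}
\leavevmode
\begin{enumerate}
\item \textup{(\cite{GW1,Ch})} If $e^{-2f}g$ is a solution on the unit ball and $f\ge-M$, then $|\nabla f|+|\nabla^2f|\le C$ on the ball of radius $\frac12$. Here $C$ depends only on $n,k,M$ and on $C^4$ bounds for $g$ and $g^{-1}$.
\item \textup{(\cite{LL2})} Every solution conformal to $dx^2$ on $\R^n$ equals some $g_z$.
\end{enumerate}
\end{proposition}

We say that a sequence of solutions is \emph{modelled on $z$ away from $P$} if the point $P$ converges, and if $w^{-2}g-g_z\to0$ in $C^6$ and $f\to0$ in $C^4$ on compact sets that avoid its limit. Proposition~\ref{prop:known} and the Evans--Krylov and Schauder estimates give the usual conclusion. If the maximum of a conformal factor tends to infinity and we rescale at a maximum point in a stereographic chart, the solutions are modelled on some $z$ away from the pole of that chart.

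\subsection{Two integral identities}

\begin{lemma}\label{lem:KW}
Let $\hat g$ be a $C^3$ metric on $\Sph^n$ with $|B|+|W|\le1$, and let $X$ be a vector field. Write $\mathcal L_X\hat g=2\phi_X\hat g+S$ with $S$ trace-free, and put $\kappa_0=8(n-2)(n-3)$. With all norms and integrals taken in $\hat g$,
\begin{equation}\label{eq:love}
 \Bigl|\int\phi_X\bigl(|W|^2+\kappa_0\sigma_2(B)\bigr)\Bigr|\le C\int|S|\bigl(|B|^2+|W|^2\bigr).
\end{equation}
If in addition $|\sum_jc_j\sigma_j(B)|\le\varepsilon$, then
\begin{equation}\label{eq:master}
 \Bigl|\int\phi_X\Bigl(\frac{c_2}{\kappa_0}|W|^2-\sum_{j\ge3}c_j\sigma_j(B)\Bigr)\Bigr|
 \le C\int|S|\bigl(|B|+|W|^2\bigr)+\varepsilon\int|\phi_X|.
\end{equation}
\end{lemma}

\begin{proof}
A divergence-free symmetric tensor is $L^2$-orthogonal to $\mathcal L_X\hat g$. Applied to $(\tr B)I-B$, this gives
\[
 2(n-1)\int\phi_X\tr B=\int\langle B,S\rangle.
\]
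Let $\mathcal R$ be the curvature tensor of $\hat g$ minus the tensor of constant curvature one. It satisfies both Bianchi identities. Therefore the Lovelock tensor $\delta^{iabcd}_{jpqrs}\mathcal R_{ab}^{pq}\mathcal R_{cd}^{rs}$ is symmetric and divergence-free \cite{Lo}. It is quadratic in $(B,W)$, and its trace is a nonzero multiple of $|W|^2+\kappa_0\sigma_2(B)$. This proves \eqref{eq:love}. Eliminating $\sigma_1(B)$ and $\sigma_2(B)$ with these two relations gives \eqref{eq:master}.
\end{proof}

\subsection{Logical architecture of the proof}\label{sec:architecture}

This subsection is only a guide. The main part of $h$ is a rapidly oscillating plane wave whose squared curvature is a prescribed function $K>0$. To leading order, a solution close to $g_z$ can exist only if $z$ is a critical point of $\int Kw_z^{4-n}dx$. We concentrate $K$ near a three-plane. This integral then has a three-dimensional ridge, on which it is proportional to a function $a^2$ of our choice.

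The function $a$ must have critical points. We arrange that all of them lie on circles near which the metric is invariant under a rotation $X_0$. Infinitely many circles are used, and they tend to $\infty$. Near such a circle, \eqref{eq:master} reduces to $c_3\int\phi_{X_0}\tr B^3\approx0$. A second, smaller term in $h$ makes this integral nonzero. This is the only place where $k\ge3$ is essential.

Four quantities compete. Let $a$ decay like $|x|^{-\gamma}$, and consider a bubble on the ridge at distance $D$ from the origin. The quadratic terms have size $D^{-2\gamma}$, and the cubic term has size about $D^{-3\gamma}$. A second bubble would contribute at least $D^{2-n}$. The region near the origin, where the curvature is large as seen from the bubble, contributes at most $D^{-1.9n}$. The choice $\gamma=3n/5$ gives
\[
 D^{2-n}\gg D^{-2\gamma},\qquad D^{-3\gamma}\gg D^{-1.9n}.
\]
The second requirement forces $a$ to decay polynomially. This is why the metric has only finitely many derivatives at $\infty$.

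\section{The background metric}\label{sec:metric}

\subsection{A function whose critical points lie on circles}

Let $X_0=x_1\partial_2-x_2\partial_1$.

\begin{lemma}\label{lem:plug}
There is $\Psi\in C^\infty(\R^3)$ such that:
\begin{enumerate}
\item $\Psi((r+4)\vartheta)=\Psi(r\vartheta)-4$ for $r\ge1$ and $\vartheta\in\Sph^2$;
\item every critical point of $\Psi$ has a neighborhood on which $X_0\ne0$ and $X_0\Psi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct a $4$-periodic family $F_t$ of functions on $\Sph^2$ and study $F_t-t$ on $\R\times\Sph^2$. Identify the northern hemisphere with the disc $\{|q|\le1\}$, compatibly with rotations. Let $F_0$ be smooth and rotation invariant, equal to $100|q|^2$ on the disc and to $0$ at the south pole. Every $F_t$ will equal $F_0$ outside $\{|q|\le\frac34\}$. There $\partial_tF_t=0$, so $F_t-t$ has no critical point.

Choose a radial $F_1$ with $F_1(0)=2$, $F_1=-20$ on $|q|=\frac14$, and $F_1\le2$ on $|q|\le\frac12$. Choose a radial $F_2$ equal to $F_1+2$ on $|q|\le\frac12$. We require both to have positive radial derivative on $\frac12\le|q|\le1$.

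Fix $q_0$ with $|q_0|=\frac14$. Let $\Phi_s$, $0\le s\le1$, be an isotopy supported in $\{|q|<\frac12\}$ with $\Phi_0(q_0)=0$ and $\Phi_1=\mathrm{id}$. Let $\beta$ be smooth with $\beta'>0$, $\beta(0)=-10$, and $\beta(\tau)=100\tau$ for $\tau\ge\frac14$. Put
\[
 F_{3+s}=(1-s)\beta(|\Phi_s|^2)+100s|\Phi_s|^2.
\]
Then $F_4=F_0$. If $\beta$ rises to $10$ quickly enough, then $F_3\ge F_2+2$ on $|q|\le\frac12$. On $[0,1]$, $[1,2]$ and $[2,3]$, interpolate linearly.

For $1\le t\le3$, the critical points of $F_t$ in the disc lie in $|q|<\frac12$, where $\partial_tF_t\ge2$. For $3\le t\le4$ there is only one, and $\partial_tF_t=10$ there. For $0\le t\le2$ the function $F_t$ is rotation invariant and $\partial_tF_t(0)=2$. In particular, for some small $\tau>0$ and all $t\in[\frac32,4+\tau]$, both one-sided $t$-derivatives exceed $1$ at every critical point of $F_t$ in the disc.

Mollify in $t$ with a narrow even kernel. Then all critical points of $F_t-t$ have $t\in(\tau,\frac32)$ modulo $4$. They lie off the poles, and $F_t$ is rotation invariant for nearby $t$.

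For $r\ge1$ put $\Psi(r\vartheta)=F_t(\vartheta)-t$ with $t=r-\frac12$. This function is rotation invariant near the unit sphere. It satisfies $\Psi(e_3)>\Psi(-e_3)$ and $\partial_3\Psi(\pm e_3)>0$. We can therefore extend it to the unit ball as a rotation invariant function with $\partial_3\Psi>0$ on the axis.
\end{proof}

\subsection{The amplitude}

Write $x=(x',x'')\in\R^3\times\R^{n-3}$, and let $\nabla'$ be the gradient in $x'$. Put
\[
 \gamma=\frac{3n}5,\qquad \omega=\log R,\qquad \delta=\omega^{-1/2},\qquad \ell(x)=(R^2+|x|^2)^{1/2},\qquad \langle x\rangle=(1+|x|^2)^{1/2},
\]
and
\[
 \psi(x')=2\gamma\delta\,\Psi\Bigl(\frac{\arsinh(|x'|/R)}{\delta}\frac{x'}{|x'|}\Bigr),\qquad a^2=R^{-2\gamma}e^\psi.
\]
Periodicity and the chain rule give
\begin{equation}\label{eq:psi}
 \bigl|\psi+2\gamma\arsinh(|x'|/R)\bigr|\le C\delta,\qquad
 |\nabla\psi|\le\frac{C_0\gamma}{\ell(x')},\qquad
 |\nabla^j\psi|\le\frac{C_j\delta^{1-j}}{\ell(x')^j}\quad(j\ge1),
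\end{equation}
where $C_0$ is absolute. In particular $a\asymp\ell(x')^{-\gamma}$. A period of $\Psi$ is compact, so Lemma~\ref{lem:plug}(ii) gives a constant $c>0$ such that, for every $\xi'\in\R^3$,
\begin{equation}\label{eq:dich}
 \begin{aligned}
 &\text{either}\quad|\nabla\psi(\xi')|\ge c\delta/\ell(\xi'),\\
 &\text{or}\quad|X_0(\xi')|\ge c\delta\ell(\xi')\ \text{ and }\ X_0\psi=0\text{ on }\{|x'-\xi'|\le c\delta\ell(\xi')\}.
 \end{aligned}
\end{equation}

With a small constant $\theta=\theta(n)>0$, define
\[
 \bar K(x'')=(1+|x''|^2+x_4x_6)^{10-n},\quad K_1=a^2\bar K,\quad K_2=\theta R^{3-n}\ell^{-2\gamma},\quad K=K_1+K_2,\quad b=\sqrt K.
\]
We shall use the following consequence of reflection in the hyperplane $x_i=\xi_i$. If a measure $\mathfrak m$ is even in $x_i$ and decreasing in $|x_i|$, then $\int\phi_iw^{4-n}d\mathfrak m$ has the sign of $-\xi_i$.

\begin{lemma}\label{lem:K}
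\leavevmode
\begin{enumerate}
\item $b\le C\ell^{-\gamma}$, $\int K\,dx\le CR^{3-2\gamma}$, and $\int K(x)\langle x-\xi\rangle^{6-2n}dx\le CK(\xi)$ for all $\xi$.
\item The measures $R^{2\gamma+n-3}K(Ry)\,dy$ converge weakly to a measure $\mathfrak m$, and their total masses converge to that of $\mathfrak m$. If $\theta$ is small, $z\mapsto\int w_z^{4-n}d\mathfrak m$ has no critical point.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first two bounds follow from $\ell(x)\le\ell(x')\langle x''\rangle$ and $n<2\gamma<2n-20$. For the third, put $D=\ell(\xi)$. The set $|x-\xi|\ge D/4$ contributes at most $CD^{6-2n}R^{3-2\gamma}\le CK_2(\xi)$. On its complement, $K_2\asymp K_2(\xi)$. If $|\xi''|\ge D/2$, then $K_1\le CR^{-2\gamma}D^{20-2n}\le CK_2(\xi)$ there. Otherwise $a\asymp a(\xi')$ there, and we use $\int\bar K(x'')\langle x''-\xi''\rangle^{9-2n}dx''\le C\bar K(\xi'')$.

(ii) By \eqref{eq:psi}, $\mathfrak m=\mathfrak m_1+\mathfrak m_2$. Here $\mathfrak m_1$ lies on $\{y''=0\}$ and has density $e^{-2\gamma\arsinh|y'|}\int\bar K$, and $\mathfrak m_2=\theta\langle y\rangle^{-2\gamma}dy$. By reflection, a critical point has $\xi=0$. Put $G_j(\lambda)=\int w_{(0,\lambda)}^{4-n}d\mathfrak m_j$. Both densities are radially decreasing, so scaling gives $\lambda G_1'\le-(n-7)G_1$ and $\lambda G_2'\le4G_2$. Also
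\[
 G_1\ge c\min\{\lambda^{7-n},\lambda^{4-n}\},\qquad G_2\le C\theta\min\{\lambda^4,\lambda^{4-n}\}.
\]
For small $\theta$ it follows that $G_1'+G_2'<0$ for all $\lambda$.
\end{proof}

\subsection{The metric}

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Put
\begin{gather*}
 \Theta(t)=\cos t\,(dx_4^2-dx_5^2)+2\sin t\,dx_4dx_5,\\
 \alpha=\frac{a(x')}{\ell(x')}(x_1dx_2-x_2dx_1),\qquad \zeta=\chi(|x''|)(x_4dx_6-x_6dx_4).
\end{gather*}
As a matrix, $\Theta^2=\Pi$, the projection onto the $(x_4,x_5)$-plane. Define
\begin{equation}\label{eq:h}
 h=\omega^{-2}\bigl(b\,\Theta(\omega x_n)+\alpha\otimes\zeta+\zeta\otimes\alpha\bigr),\qquad g=e^h,\qquad g_R=w_o^{-2}g.
\end{equation}
All derivatives of $\log b$ of positive order are bounded, and $\Theta e_n=0$. Hence
\begin{equation}\label{eq:hbounds}
 |\nabla^jh|+\ell(x')|\nabla^j\nabla'h|\le C_j\omega^{j-2}b,\qquad |\dv h|+\omega^{-1}|\nabla\dv h|\le C\omega^{-2}b.
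\end{equation}
Derivatives of $h$ of order $j$ in the metric $g_o$ are bounded by $C\omega^j\ell^{2j-\gamma}$, and $2m<\gamma$. So $g_R$ extends to a $C^m$ metric on $\Sph^n$, and $g_R\to g_o$ in $C^m$. In particular $g_R$ is $k$-admissible for large $R$.

For trace-free $h$ one has \cite[Proposition~26]{Br}
\begin{equation}\label{eq:scalgen}
 \Scal_g=\partial_i\partial_jh_{ij}-\dv(h\dv h)+\tfrac12|\dv h|^2-\tfrac14|\nabla h|^2+O\bigl(|h|^2|\nabla^2h|+|h||\nabla h|^2\bigr).
\end{equation}
For \eqref{eq:h}, the leading curvature terms arise when both derivatives fall on $\Theta$. With $c_W=2(n-3)/(n-2)$ we obtain
\begin{gather}
 \Scal_g=\partial_i\partial_jh_{ij}-\tfrac12\omega^{-2}K+O(\omega^{-3}K),\label{eq:scal}\\
 |W_g|_g^2=c_WK+\mathcal E,\qquad |\mathcal E|+\ell(x')|\nabla'\mathcal E|\le C\omega^{-1}K.\label{eq:weyl}
\end{gather}
Since $|\nabla w|\le w/\lambda$ and $w\ge\lambda/2$, formula \eqref{eq:barB} gives
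\begin{equation}\label{eq:wave}
 \bar B=bw^2\Bigl(\frac{\Theta(\omega x_n)}{2(n-2)}+o(1)\Bigr)\quad\text{uniformly, if }\omega\lambda\to\infty.
\end{equation}

\emph{From now on we assume that $[g_R]$ contains a solution $u^{4/(n-2)}g$ for a sequence $R\to\infty$.} We shall reach a contradiction.

\section{The balance law and the exclusion of small bubbles}\label{sec:balance}

\subsection{The defect of a solution}

Put $p=\frac{n+2}{n-2}$ and
\[
 L_g=-\frac4{n(n-2)}\Delta_g+\frac{\Scal_g}{n(n-1)},\qquad \cP=L_g-L_0,\qquad \cJ=L_0-pU^{p-1},
\]
where $L_0$ is the Euclidean operator. Then $L_0U=U^p$, and the kernel of $\cJ$ in $\dot H^1(\R^n)$ is spanned by the functions $\phi_iU$. By \eqref{eq:trB} and convexity,
\begin{equation}\label{eq:nu}
 L_gu=U^p(1+pv+\nu),\qquad \nu:=(1+v)^p\bigl(1+\tfrac2n\tr B\bigr)-1-pv\ge c\min\{v^2,|v|^p\}.
\end{equation}
Set
\[
 T=\int\nu\,dV,\qquad E=\|\cP U\|_{\dot H^{-1}}+\sum_i\|\cP(\phi_iU)\|_{\dot H^{-1}}.
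\]
Let $\cP_1$ and $\cP_2$ be the parts of $\cP$ that are linear and quadratic in $h$. The matrix $U\nabla^2U-\frac n{n-2}dU\otimes dU$ is a multiple of $I$, so integration by parts gives $\int U\cP_1U\,dx=0$. Differentiating in $z$, we find
\begin{equation}\label{eq:P1}
 \int U\cP_1(\phi_iU)\,dx=0.
\end{equation}

The next lemma uses only that $\tr h=0$ and that $w_o^{-2}g\to g_o$ in $C^3$.

\begin{lemma}\label{lem:defect}
Let the solutions be modelled on $z$ away from $P$. After moving $z$ by a hyperbolic distance $o(1)$, the following hold.
\begin{enumerate}
\item Put $\Xi_i=L_g^{-1}\cP(\phi_iU)$. Then $|\Xi_i|\le o(1)U$, and
\[
 \int\phi_i\nu\,dV=\int U\cP(\phi_iU)\,dx+I_i,\qquad I_i=\int\Xi_i\bigl(U^p(pv+\nu)-\cP U\bigr)dx.
\]
For every $\epsilon>0$ and all large $R$, $|I_i|\le\epsilon T+C_\epsilon E^2$.
\item $\|v\|_1\le C(T+E)$ and $1+v\ge c$.
\item Let $\eta=\eta_1^n$, where $\eta_1\ge0$ is smooth and supported away from $P$. Then
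\[
 \|\eta[f]\|_2\le C_\eta\bigl(T+E+\|\eta\tr\bar B\|_2\bigr)+o(1)\|\eta\bar B\|_2.
\]
On the support of $\eta$, $\nu=(1+o(1))\bigl(\frac{c_2}n|B|^2+\frac{p(p-1)}2v^2\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Because $w_o^{-2}g\to g_o$ in $C^3$, the ratio of the Green functions of $L_g$ and $L_0$ tends to $1$ uniformly. Put $\cK_g\varphi=U^{-1}L_g^{-1}(U^p\varphi)$. The operator $\cK_0$ is the inverse of the normalized conformal Laplacian of the unit sphere. The kernel of $\cK_g$ is $1+o(1)$ times that of $\cK_0$.

(i) We have $\Xi_i/U=p(\cK_0-\cK_g)\phi_i=o(1)$. Testing \eqref{eq:nu} against $\phi_iU$ gives $\int\phi_i\nu\,dV=\int u\cP(\phi_iU)\,dx$. Also $\int vU\cP(\phi_iU)\,dx=\int\Xi_iL_g(vU)\,dx=I_i$. In $I_i$, the term with $\nu$ is $o(T)$ and the term with $\cP U$ is $O(E^2)$. In the remaining term, the set $\{v>1\}$ contributes $o(T)$. On $\{v\le1\}$ we use $\int v^2dV\le CT$, $\|\Xi_i/U\|_2\le CE$ and Young's inequality.

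(ii) Fix a nonzero cutoff $\eta_0\ge0$ supported away from $P$. By the implicit function theorem we can move $z$ so that $\int\eta_0\phi_iv\,dV=0$ for all $i$. Equation \eqref{eq:nu} reads
\begin{equation}\label{eq:integral}
 v-p\cK_gv=\cK_g\nu-U^{-1}L_g^{-1}\cP U.
\end{equation}
On $L^1(dV)$, the operator $I-p\cK_0$ is Fredholm with kernel spanned by the $\phi_i$, and $\|\cK_g-\cK_0\|\to0$. This gives the first bound. The second follows from $1+v\ge\cK_g\bigl((1+v)^p\bigr)$, since $v\to0$ away from $P$.

(iii) Apply the $W^{2,2}$ estimate to $\eta f$ and use \eqref{eq:flin}. The commutator terms are bounded by $C\|\eta_1^{n-1}\bar\nabla f\|_2+C\|\eta_1^{n-2}f\|_2$. By integration by parts and the H\"older and Sobolev inequalities, they are at most $\epsilon\|\eta[f]\|_2+C_\epsilon\|v\|_1$. Now absorb and use (ii). The formula for $\nu$ follows from \eqref{eq:trB}.
\end{proof}

\subsection{Bubbles larger than the wavelength}

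\begin{proposition}\label{prop:balance}
Let the solutions be modelled on $z$ away from $P$, with $\omega\lambda\to\infty$. Put $Y=\omega^{-2}\int KU^2dx$. Then $(T+Y)^{-1}Kw^4dV$ converges weakly on $\Sph^n\setminus\{P\}$ to a nonzero finite measure $\mu_0$, and
\[
 \int\phi\,d\mu_0=-tP\quad\text{for some }t\ge0.
\]
\end{proposition}

\begin{proof}
Let $\varphi$ be $U$ or $\phi_iU$. Then $(\lambda+|x-\xi|)|\nabla\varphi|\le CU$. Write
\[
 \varphi\,\partial_i\partial_jh_{ij}=\dv(\varphi\dv h)-\nabla\varphi\cdot\dv h.
\]
We apply Hardy's inequality, centered at $\xi$ for the last term and at $0$ for the quadratic terms of \eqref{eq:scal}. With \eqref{eq:hbounds} this gives
\[
 E^2\le C\omega^{-4}(1+\lambda^{-2})\int KU^2dx=o(Y).
\]
By \eqref{eq:P1} and \eqref{eq:scal},
\[
 \int U\cP(\phi_iU)\,dx=-c'\omega^{-2}\int\phi_iKU^2dx+o(Y),\qquad c'=\frac1{2n(n-1)}.
\]
So by Lemma~\ref{lem:defect}(i), the positive measure $\mu=\nu\,dV+c'\omega^{-2}KU^2dx$ satisfies
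\begin{equation}\label{eq:bary}
 \int\phi\,d\mu=o(T+Y).
\end{equation}
Note that $Y\le C\|K\|_{L^{n/2}(dx)}\to0$, and that $\nu\to0$ locally uniformly away from $P$. If $T$ did not tend to zero, $\mu$ would concentrate at $P$, against \eqref{eq:bary}. Hence $T\to0$ and $(T+E)^2=o(T+Y)$.

By \eqref{eq:wave}, $\tr\bar B=o(bw^2)$. Lemma~\ref{lem:defect}(iii) and \eqref{eq:Blin} now give
\[
 \|\eta(B-\bar B)\|_2+\|\eta v\|_2\le o\bigl(\sqrt{T+Y}\bigr)+o(1)\|\eta bw^2\|_2.
\]
Also $\omega^{-2}KU^2dx=(\omega w)^{-2}Kw^4dV$, and $\omega w\to\infty$ uniformly. Therefore, with a constant $\kappa>0$,
\[
 \int\eta^2d\mu=(\kappa+o(1))\int\eta^2Kw^4dV+o(T+Y).
\]
It follows that $\mu/(T+Y)$ converges to a nonzero measure of the form $\kappa\mu_0+t'\delta_P$. By \eqref{eq:bary} its barycenter is zero. In particular $\mu_0\ne0$.
\end{proof}

\subsection{Plane waves}

For $s>0$ put $H_s(y)=s^{-2}\bigl(\Theta(sy_n)-\Theta(0)-sy_n\Theta'(0)\bigr)$, and extend this to $s=0$ by continuity. In this subsection $z=o$ unless $\lambda$ is displayed.

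\begin{lemma}\label{lem:plane}
Let $\cP_1,\cP_2$ be formed with $H_s$, where $s\ge0$. Let $v_1\in\dot H^1$ solve $\cJ v_1=-\cP_1U$. Let $B_1$ be the derivative at $t=0$ of the tensor $B$ of $(U+tv_1)^{4/(n-2)}e^{tH_s}$. Then
\[
 \int U\cP_2(\phi_0U)\,dy+\int v_1\cP_1(\phi_0U)\,dy-\frac{p(p-1)}2\int\phi_0\frac{v_1^2}{U^2}\,dV\le0<\int\phi_0|B_1|^2dV.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:love} with $X=\bar\nabla\phi_0$ to a smooth one-parameter deformation of $g_o$, and take the coefficient of $t^2$. This gives
\[
 \int\phi_0\bigl(|W_1|^2+\kappa_0\sigma_2(B_1)\bigr)dV=0,
\]
where $W_1$ is the linearized Weyl tensor. By density this holds for variations in $W^{2,2}(\Sph^n)$, and ours is of this class. In our case $\tr B_1=0$, so $\sigma_2(B_1)=-\frac12|B_1|^2$. Also $|W_1|^2=c_Ww^4$. The second inequality follows from \eqref{eq:up}.

For a trace-free field $H$ and $z=(0,\lambda)$, let $\cY(H,\lambda)$ be the critical value of
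\[
 \varphi\longmapsto\int\bigl(U\cP_2U+2\varphi\cP_1U+\varphi\cJ\varphi\bigr)dy.
\]
It exists by \eqref{eq:P1}, and it is attained at $v_1$. The expression on the left in the lemma equals $\frac1{n-2}\partial_\lambda\cY(H_s,\lambda)$ at $\lambda=1$.

The displayed integral is half the second variation, in both $u$ and $h$, of $\int(uL_gu-\frac2{p+1}u^{p+1})\,dv_g$ at the critical point $(U,0)$. This functional is invariant under diffeomorphisms and conformal changes. Hence $\cY$ is unchanged when the trace-free part of $\mathcal L_Zdy^2$ is added to $H$. This holds first for compactly supported $Z$, and then, by a cutoff, for quadratic polynomials $Z$. Every affine trace-free field has this form. By scaling we conclude that
\begin{equation}\label{eq:Yscale}
 s^4\cY(H_s,\lambda)=\cY(\Theta(sy_n),\lambda)=:\cY_0(s\lambda),\qquad \cY_0(s)=O(s^4).
\end{equation}

Take $H=\Theta(sy_n)$ and write $y_4+iy_5=\varrho e^{i\vartheta}$. Since $\dv H=0$ and $H^2=\Pi$, formula \eqref{eq:scalgen} gives $\int U\cP_2U=C_1-C_2s^2$. Moreover $\cP_1U=Q\cos(2\vartheta-sy_n)$, where $Q\ge0$ is independent of $s$ and $\vartheta$. On the angular mode $e^{2i\vartheta}$, the operator $\cJ$ is positive definite. It acts there as a real Schr\"odinger operator on functions independent of $\vartheta$, so its inverse has a nonnegative symmetric kernel. Thus
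\[
 \cY_0(s)=C_1-C_2s^2-\int_\R\cos(st)\,d\mathfrak n(t),
\]
where $\mathfrak n$ is a positive measure independent of $s$. Its second moment is finite because $Q=O(|y|^{-n})$. By \eqref{eq:Yscale},
\[
 \cY_0(s)=-\int\bigl(\cos st-1+\tfrac12s^2t^2\bigr)d\mathfrak n,\qquad s\cY_0'(s)=-\int st\,(st-\sin st)\,d\mathfrak n\le0.
\]
This proves the first inequality for $s>0$. The case $s=0$ follows by continuity.
\end{proof}

\subsection{A uniform upper bound}

\begin{proposition}\label{prop:sup}
We have $\sup_{\R^n}u\le C$.
\end{proposition}

\begin{proof}
The function $u$ tends to zero at infinity. If $\max u\to\infty$, the solutions are modelled on some $z$ with $\lambda\to0$, away from $P=e_0$.

Suppose first that $\omega\lambda\to\infty$. Since $K(\xi+\lambda y)/K(\xi)\to1$ locally, the measure $\mu_0$ of Proposition~\ref{prop:balance} is a positive multiple of $w^4dV$. This contradicts \eqref{eq:up}.

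Suppose next that $\omega\lambda\to s<\infty$. We remove the $1$-jet of $h$ at $\xi$. To do so, pull back by a diffeomorphism that is a quadratic polynomial near $\xi$, is the identity for $|x-\xi|\ge1$, and is $O(b(\xi)/\omega)$-close to the identity in every $C^j$. Then absorb the determinant of the new metric into $u$. This changes $\nabla^2h$ by $o(b)$, and Lemma~\ref{lem:defect} still applies.

Use the coordinates $y=(x-\xi)/\lambda$ and put $\fe=\lambda^2b(\xi)$. After a rotation of the $(y_4,y_5)$-plane,
\[
 \fe^{-1}h\to H_s\ \text{ in }C^2_{\rm loc},\qquad |\nabla_y^jh|\le C\lambda^2b\,\langle y\rangle^{2-j}\quad(j\le2).
\]
By Lemma~\ref{lem:K}(i),
\[
 \int_{|y|\ge M}\lambda^4K\langle y\rangle^{6-2n}dy\le C\fe^2(M^{6-n}+\lambda^{n-6}).
\]
This controls the tails of all quadratic integrals. From now on $\cP_1,\cP_2$ are formed with $H_s$. For $\varphi=U$ or $\phi_iU$, we get $\fe^{-1}\cP\varphi\to\cP_1\varphi$ in $\dot H^{-1}$. In view of \eqref{eq:P1}, we also get
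\[
 \fe^{-2}\int U\cP(\phi_0U)\to\int U\cP_2(\phi_0U).
\]

Put $\Omega=\{\phi_0\le\frac12\}$. Lemma~\ref{lem:defect}(i) gives $T\le C\fe^2+C\int_\Omega\nu\,dV$. So $T\to0$. By Lemma~\ref{lem:defect}(iii), $\int_\Omega\nu\,dV\le C(\fe+T)^2$. Hence $T\le C\fe^2$.

By \eqref{eq:integral}, $v/\fe\to v_1/U$ in $L^1(dV)$, where $\cJ v_1=-\cP_1U$. By \eqref{eq:flin} the convergence holds in $W^{2,2}_{\rm loc}(\R^n)$. Now consider $I_0$. The term with $\nu$ and the set $\{v>1\}$ contribute $o(\fe^2)$. The functions $\fe^{-1}v1_{\{v\le1\}}$ converge weakly in $L^2(dV)$, and $\fe^{-1}\Xi_0\to L_0^{-1}\cP_1(\phi_0U)$ in $\dot H^1$. Therefore $\fe^{-2}I_0\to\int v_1\cP_1(\phi_0U)$.

Since $\phi_0\nu\ge0$ for $|y|\ge1$, Fatou's lemma and Lemma~\ref{lem:defect} give
\[
 \int\phi_0\Bigl(\frac{c_2}n|B_1|^2+\frac{p(p-1)}2\frac{v_1^2}{U^2}\Bigr)dV\le\int U\cP_2(\phi_0U)\,dy+\int v_1\cP_1(\phi_0U)\,dy.
\]
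This contradicts Lemma~\ref{lem:plane}.
\end{proof}

\section{Reduction to one bubble}\label{sec:one}

\subsection{The highest bubble}

Let $u_o=u/U_o$, let $x_0\in\Sph^n$ be a maximum point of $u_o$, and put $\Lambda=u_o(x_0)^{-2/(n-2)}$. The equation at $x_0$ gives $\Lambda\le C$.

If $\Lambda\ge c$, Proposition~\ref{prop:known} shows that the solutions converge on all of $\Sph^n$ to a round metric $g_z$. In this case we take this $z$, and Proposition~\ref{prop:fill} below will follow from its last step alone. Until then we assume $\Lambda\to0$. The solutions are then modelled on some $z$ away from the $g_o$-antipode $P$ of $x_0$.

In both cases $\lambda\ge c$, by Proposition~\ref{prop:sup}. Put
\[
 D=(R^2+|\xi|^2+\lambda^2)^{1/2}.
\]
Then $\Lambda\asymp\lambda/(1+|\xi|^2+\lambda^2)\ge cD^{-2}$. On compact sets away from $P$ we have $w\asymp\Lambda w_o$. As $w\ge\lambda/2$, it follows that $\ell\ge cD$ and $Kw^4\le CD^{8-2\gamma}$ on such sets. Proposition~\ref{prop:balance} therefore gives
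\begin{equation}\label{eq:Tsmall}
 T+Y\le CD^{8-2\gamma}.
\end{equation}

\begin{lemma}\label{lem:locate}
Let $\lambda\ge c$ and $\lambda/D\to0$. Suppose that positive multiples of $Kw^4dV$ converge on $\Sph^n\setminus\{e_0\}$ to a nonzero finite measure $\mu_0$ with $\int\phi_0\,d\mu_0\le0$. Then $|\xi''|\le C\lambda$ and $\lambda\le CR$.
\end{lemma}

\begin{proof}
For fixed $M$, on $\{|x-\xi|\le M\lambda\}$ we have
\begin{equation}\label{eq:freezeK}
 K=(1+o(1))\bigl(a(\xi')^2\bar K(x'')+K_2(\xi)\bigr).
\end{equation}
If $\ell(\xi')\ge cD$, this follows from \eqref{eq:psi}. Otherwise both $K_1$ and $a(\xi')^2\bar K$ are at most $CR^{-2\gamma}D^{20-2n}=o(K_2)$ there.

Write $\mu_0=\mu_1+\mu_2$ accordingly. The measure $\mu_2$ is a multiple of $w^4dV$. By \eqref{eq:up}, $\mu_1$ is nonzero and is not such a multiple. This excludes $|\xi''|/\lambda\to\infty$, so $\ell(\xi')\asymp D$. The mean of $K_1$ over $\{|x-\xi|\le M\lambda\}$ is then at most $C_MD^{-2\gamma}\lambda^{3-n}$, while $K_2\asymp R^{3-n}D^{-2\gamma}$. Since $\mu_1\ne0$, we get $\lambda\le CR$.
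\end{proof}

We distinguish the \emph{near case} $D\le R^{200}$ from the \emph{far case} $D>R^{200}$. Integration over the unit ball gives $Y\ge c\,\omega^{-2}R^{-2\gamma}(\lambda/D^2)^{n-2}$. In the far case, \eqref{eq:Tsmall} then yields
\[
 (\lambda/D)^{n-2}\le C\omega^2R^{2\gamma}D^{n+6-2\gamma}\to0.
\]
Moreover $|x_0|\to\infty$, so $P$ lies in the unit ball of $\R^n$ and $\phi(P)\to e_0$. By Proposition~\ref{prop:balance} and Lemma~\ref{lem:locate},
\begin{equation}\label{eq:far}
 \lambda\le CR\le CD^{1/200}\quad\text{in the far case}.
\end{equation}

\subsection{Absence of a second bubble}

\begin{lemma}\label{lem:single}
Let $r$ be the $g_z$-distance from $P$. For every $\tau\in(0,1)$,
\[
 2\tau\log r-C_\tau\le f\le C.
\]
\end{lemma}

\begin{proof}
The upper bound is Lemma~\ref{lem:defect}(ii). Let $d$ be the chordal distance of $g_o$. We claim that for every $\epsilon>0$ there is $M$ such that, for large $R$,
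\begin{equation}\label{eq:nosecond}
 d(x,x_0)\,u_o(x)^{\frac2{n-2}}\le\epsilon\quad\text{whenever }d(x,x_0)\ge M\Lambda.
\end{equation}
Otherwise this fails at points $x_1$ with $d_1:=d(x_1,x_0)\gg\Lambda$. Let $x_2$ maximize $(\frac12d_1-d(\cdot,x_1))u_o^{2/(n-2)}$, and put $\Lambda_2=u_o(x_2)^{-2/(n-2)}$. Then $\Lambda_2\le Cd_1$ and $d(x_2,x_0)\asymp d_1$. By Proposition~\ref{prop:known}(i), $u_o\asymp u_o(x_2)$ on a ball of radius $c\Lambda_2$ about $x_2$. On this ball $U/U_o\asymp(\Lambda/d_1^2)^{(n-2)/2}$, so $v\to\infty$ there. Hence
\[
 T\ge c\int_{\text{ball}}u^pU\,dx\ge c\Bigl(\frac{\Lambda\Lambda_2}{d_1^2}\Bigr)^{\frac{n-2}2}.
\]
Proposition~\ref{prop:sup} says that $u_o^{-2/(n-2)}\ge c\,d(\cdot,\infty)^2$. Apply this at $x_0$ and $x_2$, and use $\Lambda\le\Lambda_2$. We get $d_1^2\le C\Lambda_2$. Thus $T\ge c\Lambda^{(n-2)/2}\ge cD^{2-n}$. This contradicts \eqref{eq:Tsmall} and proves the claim.

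Now put $d=d(\cdot,x_0)$ and $\mathcal V=d^{-(n-2)(1-\tau)}$. The metric $d^{-4}g_o$ is flat. With $\beta=\bar\nabla_{g_o}\log d^2$, formula \eqref{eq:conf} therefore shows that the Schouten tensor of $\mathcal V^{4/(n-2)}g_o$ is
\[
 \tfrac\tau2g_o+\tau(1-\tau)\bigl(\tfrac12|\beta|^2g_o-\beta\otimes\beta\bigr).
\]
Since $(-1,1,\dots,1)\in\Gamma_k$, this tensor lies in $\Gamma_k$, at distance at least $c_\tau d^{-2}$ from the boundary. The same holds with $g_R$ in place of $g_o$, for large $R$. At an interior maximum of $u_o/\mathcal V$, the equation would give $u_o^{4/(n-2)}\ge c_\tau d^{-2}$. For small $\epsilon$ this is excluded by \eqref{eq:nosecond}. So the maximum over $\{d\ge M\Lambda\}$ is attained on the boundary. It follows that $1+v\le C(1+d/\Lambda)^{(n-2)\tau}$. Since $1+d/\Lambda\le C/r$, the lower bound for $f$ follows.
\end{proof}

\subsection{Filling in the distant region}

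Define
\[
 \begin{array}{llll}
 \tilde h=h,&\Sigma=\R^n,&\varepsilon=0&\text{in the near case},\\[1mm]
 \tilde h=\bigl(1-\chi(|x|/2D^{0.01})\bigr)h,\quad&\Sigma=\{|x|\ge2D^{0.01}\},\quad&\varepsilon=D^{-1.9n}\quad&\text{in the far case}.
 \end{array}
\]
Thus $\tilde h=h$ on $\Sigma$. On the support of $\tilde h$ we have $D\le\ell^{200}$, and hence $w\le C\ell^{400}$. So $|\bar\nabla^j\tilde h|\le C\ell^{401j-\gamma}$, and
\begin{equation}\label{eq:tildeh}
 \|\tilde h\|_{C^6(g_z)}\le CD^{-10}.
\end{equation}
In the far case, \eqref{eq:far} shows that $\R^n\setminus\Sigma$ contains $P$ and has $g_z$-diameter at most $CD^{-1.985}$. In particular its measure is at most $\varepsilon$.

\begin{proposition}\label{prop:fill}
After moving $z$ by $o(1)$, there is $\tilde f\in C^3(\Sph^n)$, orthogonal to all $\phi_i$, with $\|\tilde f\|_{C^2(g_z)}\le CD^{-10}$, such that the metric $e^{-2\tilde f}w^{-2}e^{\tilde h}$ satisfies
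\[
 \Bigl|\sum_jc_j\sigma_j(B)\Bigr|\le C\varepsilon.
\]
\end{proposition}

\begin{proof}
Put $\rho=D^{-1.98}$ in the far case. In the near case let $\rho$ be any sufficiently small positive number. Then $\tilde h=h$ on $\{r\ge\rho\}$.

Fix a small $r_0>0$. By \eqref{eq:tildeh} and the implicit function theorem, there is a solution $g_*=e^{-2f_*}w^{-2}e^{\tilde h}$ on $\{r\le2r_0\}$ with $f_*=f$ on the boundary and $f_*\to0$ in $C^{3,1/2}$. Put $F=f-f_*$ and $A_*=g_*^{-1}A_{g_*}=\frac12I+o(1)$. On $\{\rho\le r\le2r_0\}$, with derivatives taken in $g_*$,
\begin{equation}\label{eq:F}
 \cF\bigl(A_*+\nabla^2F+dF\otimes dF-\tfrac12|dF|^2I\bigr)=\tfrac12e^{-2F},\qquad \cF(A_*)=\tfrac12.
\end{equation}
Let $\mathcal A=\cF'(A_*):\nabla^2+1$. Its second-order part is close to $\frac1n\bar\Delta$. If $r_0$ is small and $R$ is large, then
\begin{equation}\label{eq:Abar}
 \mathcal Ar^{3-n}\le-cr^{1-n},\qquad \mathcal A(8r_0^2-r^2)\le-c.
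\end{equation}
In particular $\mathcal A$ satisfies the maximum principle.

\smallskip\noindent\emph{Step 1: upper bound.}
Concavity of $\cF$ and \eqref{eq:F} give $\mathcal AF\ge0$. By Lemma~\ref{lem:single}, $F\le C$ at $r=\rho$. Hence $F\le C(\rho/r)^{n-3}$.

\smallskip\noindent\emph{Step 2: a first lower bound.}
For $0<t\le r_0$ put
\[
 \Phi_t=\frac1{400}\log\bigl(1+(t/r)^{200}\bigr),\qquad s=-r\,\partial_r\Phi_t\in(0,\tfrac12).
\]
Up to an error $O(s/r)+o(s/r^2)$, the tensor $-\nabla^2\Phi_t+d\Phi_t\otimes d\Phi_t-\frac12|d\Phi_t|^2I$ has tangential and radial eigenvalues
\[
 \frac{s(2-s)}{2r^2}\ge\frac{3s}{4r^2},\qquad \frac{\partial_rs}r-\frac{s(2-s)}{2r^2}\ge-\frac{201s}{r^2}.
\]
Since $n\ge300k$, it lies in $\Gamma_k$, and its $\cF$-value is at least $cs/r^2$. Suppose that $-\Phi_t$ touches $F$ from below at an interior point. Superadditivity and \eqref{eq:F} then give
\[
 cs/r^2\le e^{2\Phi_t}-1\le Cs\max\{1,t/r\}.
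\]
This is impossible for small $r_0$.

Use Lemma~\ref{lem:single} with $\tau=10^{-4}$. Since $F\to0$ away from $P$, we have $F>-\Phi_{r_0}$ for large $R$. The inequality $F>-\Phi_t$ holds at $r=2r_0$ for all $t$, and at $r=\rho$ for $t\ge\rho^{0.999}$. Decreasing $t$ to $\rho^{0.999}$, we obtain $F\ge-\rho^{3.8}$ for $r\ge\rho^{0.98}$.

\smallskip\noindent\emph{Step 3: the improved lower bound.}
On $\{\rho^{0.98}\le r\le2r_0\}$ consider
\[
 \Phi=\rho^3(\rho^{0.98}/r)^{n-3}+t(8r_0^2-r^2),\qquad 0\le t\le t_0,
\]
with $t_0$ small and fixed. Then $[\Phi]$ is small, and \eqref{eq:Abar} gives $\mathcal A\Phi\le-c[\Phi]$. If $-\Phi$ touched $F$ from below at an interior point, \eqref{eq:F} would give $\mathcal A\Phi\ge-C[\Phi]^2$, a contradiction. By Step~2, $F>-\Phi$ on the boundary for all $t$, and everywhere for $t=t_0$. Decreasing $t$ to $0$ and using Step~1, we find
\[
 |F|\le C\rho^{0.98n}\quad\text{for }r_0/2\le r\le2r_0.
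\]
In the near case we let $\rho\to0$. In both cases $|F|\le C\varepsilon$ on this annulus.

\smallskip\noindent\emph{Step 4: gluing.}
On the annulus, $F$ solves a homogeneous linear uniformly elliptic equation with bounded $C^1$ coefficients. So $F=O(\varepsilon)$ in $C^{2,1/2}$ on $\{r_0\le r\le\frac32r_0\}$. Interpolate there with a fixed cutoff between $f_*$ inside and $f$ outside. The resulting function $\tilde f$ tends to zero in $C^{3}(\Sph^n)$, and it solves \eqref{eq:poly} with an error $O(\varepsilon)$ in $C^{0,1/2}$. (When $\Lambda\ge c$, take $\tilde f=f$.) Move $z$ by $o(1)$ to make $\tilde f$ orthogonal to the $\phi_i$. Schauder estimates for the equation linearized at $g_z$, together with \eqref{eq:tildeh}, give the $C^2$ bound.
\end{proof}

\section{The cubic obstruction}\label{sec:obstruction}

We now write $f$ for $\tilde f$ and put $\hat w=we^f$. The symbols $B$ and $W$ refer to $\hat g=\hat w^{-2}e^{\tilde h}$, and $\bar B$ is formed with $\tilde h$. Put
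\[
 G=\int_\Sigma Kw^4dV.
\]
Integration of $K_2$ over $\{|x-\xi|\le\lambda\}$ gives $G\ge cR^{3-n}D^{-2\gamma}$. Hence $\varepsilon\le D^{-10}G$. Equation \eqref{eq:flin} holds on the whole sphere with an additional error $O(\varepsilon)$. By the $W^{2,2}$ estimate, \eqref{eq:wave} and \eqref{eq:tildeh},
\begin{equation}\label{eq:Bnorm}
 \|B\|_2^2+\|W\|_2^2\le CG,\qquad \|B\|_\infty+\|W\|_\infty\le CD^{-10}.
\end{equation}

If $X$ is a Euclidean Killing field, then $\phi_X=-X\log\hat w$. Integration by parts gives
\begin{equation}\label{eq:killing}
 \int\phi_X|W|^2dv_{\hat g}=-\frac1{n-4}\int X\bigl(|W_{e^{\tilde h}}|^2\bigr)\hat w^{4-n}dx.
\end{equation}

\subsection{The position of the bubble}

\begin{proposition}\label{prop:position}
We have $\lambda\to\lambda_0\in(0,\infty)$, $\xi''\to0$ and $|\nabla\psi(\xi')|=o(\delta/D)$.
\end{proposition}

\begin{proof}
Apply \eqref{eq:master} with $X=\bar\nabla\phi_i$. Then $\phi_X=-\phi_i+o(1)$. Since $\lambda\ge c$, we have $|S|\le C\omega^{-1}bw^2$ on $\Sigma$ and $|S|\le C$ elsewhere. By \eqref{eq:weyl} and \eqref{eq:Bnorm},
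\begin{equation}\label{eq:fast}
 \int_\Sigma\phi_iKw^4dV=o(G),\qquad 0\le i\le n.
\end{equation}

Suppose that $\lambda\ge cD$. By \eqref{eq:far} we are in the near case. If $D/R$ is bounded, then $z/R$ converges to a critical point of the function in Lemma~\ref{lem:K}(ii), which is impossible. If $D/R\to\infty$, the convergence of measures in that lemma shows that $G^{-1}Kw^4dV$ concentrates at one point. This contradicts \eqref{eq:fast}. Hence $\lambda/D\to0$.

By \eqref{eq:fast}, Lemma~\ref{lem:locate} applies. So $|\xi''|\le C\lambda$, $\lambda\le CR$ and $\ell(\xi')/D\to1$. It follows that
\begin{equation}\label{eq:tail}
 G\asymp D^{-2\gamma}\lambda^{7-n},\qquad \int_{|x-\xi|\ge r}Kw^4dV\le C(\lambda/r)^{n/2}G\quad(\lambda\le r\le D/4).
\end{equation}
Indeed, on $\{|x-\xi|\le D/4\}$ we have $K\asymp D^{-2\gamma}(\bar K+R^{3-n})$, and direct integration gives these bounds. The complement contributes at most
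\[
 C(\lambda/D^2)^{n-4}R^{3-2\gamma}\le C(\lambda/D)^{2n-8-2\gamma}D^{-2\gamma}\lambda^{7-n}.
\]
Since $\ell(x')\ge R\ge c\lambda$, it also follows that $\int K\ell(x')^{-2}w^4dV\le CG/D^2$.

Next apply \eqref{eq:master} and \eqref{eq:killing} to a constant unit vector $e\in\R^3$. Here $|\phi_X|\le C$, and $|S|\le C\omega^{-2}b/\ell(x')$ on $\Sigma$. Using \eqref{eq:weyl}, \eqref{eq:Bnorm} and the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:slow}
 \Bigl|\int_\Sigma\partial_eK\,\hat w^{4-n}dx\Bigr|\le\frac{CG}{\omega D}.
\end{equation}

Let $\mu_1$ and $\mu_2$ be the limits of $G^{-1}K_1w^4dV$ and $G^{-1}K_2w^4dV$, and let $|\mu_j|$ be their masses. By \eqref{eq:tail} they have no mass at $e_0$, and they are described by \eqref{eq:freezeK}.

Suppose that $\lambda\to\infty$. Then $\mu_1$ is the limit of multiples of $w^{4-n}dx'$ on $\{x''=0\}$. The equations \eqref{eq:fast} with $i\ge4$ give $\xi''/\lambda\to0$. By scaling and \eqref{eq:up}, the equation with $i=0$ gives
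\[
 (n-7)|\mu_1|=4|\mu_2|.
\]
Both masses are therefore positive. So $\lambda\asymp R$, and hence $R/D\to0$. Take $e=\xi'/|\xi'|$. For $|x-\xi|=o(D)$ we have $D\partial_e\log K_1\le C_0\gamma+o(1)$ and $D\partial_e\log K_2\to-2\gamma$. By \eqref{eq:slow} and \eqref{eq:tail},
\[
 0\le C_0|\mu_1|-2|\mu_2|=\Bigl(C_0-\frac{n-7}2\Bigr)|\mu_1|.
\]
This is false when $n>2C_0+7$.

So $\lambda\to\lambda_0$ and $\xi''$ converges. Then $\mu_2=0$, and $\mu_1$ is a multiple of $\bar K(x'')w^{4-n}dx$. In orthonormal coordinates that diagonalize $|x''|^2+x_4x_6$, the function $\bar K$ is even and decreasing in the modulus of each coordinate. By reflection, \eqref{eq:fast} gives $\xi''\to0$.

Finally, on $\{|x-\xi|\le D/4\}$, \eqref{eq:psi} gives
\[
 |\nabla'K-K\nabla\psi(\xi')|\le C\frac{|x-\xi|}{\delta D^2}K+\frac{CK_2}D.
\]
With \eqref{eq:tail} and \eqref{eq:slow}, this yields $|\nabla\psi(\xi')|\le C/(\omega D)=o(\delta/D)$.
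\end{proof}

\subsection{The rotation identity}

By Proposition~\ref{prop:position}, the second alternative of \eqref{eq:dich} holds. Put
\[
 \varrho=|X_0(\xi')|\ge c\delta D,\qquad e=X_0(\xi')/\varrho,\qquad \phi_e=\frac{e\cdot(x-\xi)}w,\qquad a_0=a(\xi')\asymp D^{-\gamma}.
\]

\begin{lemma}\label{lem:rot}
We have $\int\phi_e\tr B^3\,dV=O\bigl(D^{-10}\|B\|_3^3+D^{-1.9n}\bigr)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:master} and \eqref{eq:killing} with $X=X_0$. Apart from $\psi$, every ingredient of $\tilde h$ is invariant under $X_0$. So $S$ and $X_0(|W_{e^{\tilde h}}|^2)$ vanish on $\{|x'-\xi'|\le c\delta D\}$. Everywhere they are bounded by $C\sqrt{K_1}\le Ca\langle x''\rangle^{10-n}$. Their contribution is at most
\[
 C\int a\,dx'\int\langle x''\rangle^{10-n}(\delta D+|x''|)^{8-2n}dx''\le C(\delta D)^{15-2n}\le D^{-1.9n}.
\]
The vector $X_0(x)-X_0(\xi)$ is orthogonal to $x-\xi$, and $|X_0|\le C\varrho w$. Hence
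\[
 \phi_X=-\frac\varrho\lambda\bigl(\phi_e+O(D^{-10})\bigr).
\]
Since $\tr B=O(|B|^2+\varepsilon)$, we also have
\[
 \sum_{j\ge3}c_j\sigma_j(B)=\frac{c_3}3\tr B^3+O\bigl(D^{-10}|B|^3+\varepsilon\bigr).
\]
As $k\ge3$, we have $c_3\ne0$, and the lemma follows.
\end{proof}

\subsection{Nonvanishing of the cubic term}

For a trace-free field $H$, the linearization of \eqref{eq:barB} is
\begin{equation}\label{eq:Bprime}
 \bar B'[H]=w^2A'[H]-w\,\Gamma'^l[H]\,\partial_lw-\lambda^{-1}wH+\tfrac12H(\nabla w,\nabla w)I.
\end{equation}
Here $A'$ is the linearized Euclidean Schouten tensor, and $\Gamma'^l_{ij}=\frac12(\partial_iH_{jl}+\partial_jH_{il}-\partial_lH_{ij})$. Let $f'$ be orthogonal to the $\phi_i$ and solve $(\bar\Delta+n)f'=-\tr\bar B'[H]$ modulo their span. Put
\[
 \cB[H]=\bar B'[H]+\bar\nabla^2f'+f'I,\qquad \mathcal N(H)=\bigl\|w^2(|H|+|\nabla H|+|\nabla^2H|)\bigr\|_3.
\]
Since $\lambda\asymp1$, the $W^{2,3}$ estimate, \eqref{eq:Blin} and \eqref{eq:flin} give
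\begin{equation}\label{eq:L3}
 \|\cB[H]\|_3\le C\mathcal N(H),\qquad \|B-\cB[\tilde h]\|_3\le C\bigl(D^{-10}\mathcal N(\tilde h)+\varepsilon\bigr).
\end{equation}

We freeze the $x'$-dependence of $h$ at $\xi'$. Define
\[
 H^{(1)}=\omega^{-2}\sqrt{\bar K}\,\Theta(\omega x_n),\qquad H^{(0)}=e\otimes\zeta+\zeta\otimes e,\qquad \beta=\frac{\varrho}{\omega^2\ell(\xi')}.
\]
Then $\mathcal N(H^{(j)})\le C$ and $c\,\omega^{-5/2}\le\beta\le\omega^{-2}$. We claim that
\begin{equation}\label{eq:freeze}
 \mathcal N\bigl(\tilde h-a_0(H^{(1)}+\beta H^{(0)})\bigr)\le Ca_0R^{-1/2}.
\end{equation}
On $\{|x-\xi|\le\sqrt R\}$, the difference and its first two derivatives are $O(a_0R^{-1/2})$. This follows from \eqref{eq:psi} and from $\sqrt{K_2}\le Ca_0R^{(3-n)/2}$. On the complement it suffices to bound $\int(b^3+a_0^3)w^{6-n}dx$. The part with $|x-\xi|\le D/4$ is $O(a_0^3R^{-(n-12)/2})$. The rest is $O(D^{12-2n}+a_0^3D^{12-n})$, and $a_0^3\asymp D^{-1.8n}$. This proves \eqref{eq:freeze}.

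Lemma~\ref{lem:rot}, \eqref{eq:L3} and \eqref{eq:freeze} give
\[
 \int\phi_e\tr\bigl(\cB[H^{(1)}]+\beta\cB[H^{(0)}]\bigr)^3dV=O(R^{-1/2}).
\]
Reflection in the hyperplane $e\cdot(x-\xi)=0$ preserves $w$ and $H^{(1)}$, and changes the signs of $\phi_e$ and $H^{(0)}$. So the terms of even degree in $\beta$ vanish. Dividing by $\beta$, we obtain
\begin{equation}\label{eq:zero}
 \int\phi_e\tr\bigl(\cB[H^{(1)}]^2\,\cB[H^{(0)}]\bigr)dV\longrightarrow0.
\end{equation}

We now compute this limit directly. After a Euclidean motion of $x'$ we may assume that $\xi'=0$ and that $e$ is fixed. As in \eqref{eq:wave}, $\bar B'[H^{(1)}]$ differs from the trace-free tensor $w^2\sqrt{\bar K}\,\Theta/(2(n-2))$ by $o(1)$ in $L^3$. The same is then true of $\cB[H^{(1)}]$. Hence
\[
 \cB[H^{(1)}]^2\longrightarrow\frac{w^4\bar K}{4(n-2)^2}\Pi\quad\text{in }L^{3/2}.
\]
The tensor $\cB[H^{(0)}]\in L^3$ depends continuously on $(\xi'',\lambda)$, so we evaluate it at $(0,\lambda_0)$. We have $\dv H^{(0)}=0$, and $\zeta\cdot\nabla w=0$ when $\xi''=0$. Thus $\tr\bar B'[H^{(0)}]=0$ and $f'=0$. Moreover $A'[H^{(0)}]=-\Delta H^{(0)}/(2(n-2))$, and $H^{(0)}$ has no component in the $(x_4,x_5)$ block. Only the second term of \eqref{eq:Bprime} contributes, and
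\[
 \tr\bigl(\Pi\,\cB[H^{(0)}]\bigr)=-w\,\partial_ew\,\partial_4\zeta_4=\frac{w^2\phi_e}{\lambda_0}\,x_4x_6\frac{\chi'(|x''|)}{|x''|}.
\]
The limit in \eqref{eq:zero} is therefore a positive multiple of
\begin{equation}\label{eq:nonzero}
 \int_{\R^n}\phi_e^2\,w^{6-n}\,\frac{\chi'(|x''|)}{|x''|}\,x_4x_6\,\bigl(1+|x''|^2+x_4x_6\bigr)^{10-n}dx.
\end{equation}
Symmetrize under $x_4\mapsto-x_4$. The product of the last two factors becomes strictly negative wherever $x_4x_6\ne0$. Since $\chi'\le0$ and $\chi'\not\equiv0$, the integral \eqref{eq:nonzero} is positive. This contradicts \eqref{eq:zero}.

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The contradiction shows that $[g_R]$ contains no solution when $R$ is large. As explained after \eqref{eq:conf}, it then contains no $C^2$ metric of constant $\sigma_k$-curvature. By Section~\ref{sec:metric}, $g_R$ is smooth on $\R^n$, is $k$-admissible, and tends to the round metric in $C^m(\Sph^n)$.
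\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
Fix a large $R$. By \eqref{eq:weyl}, $g_R$ is not conformally flat. Approximate it in $C^m$ by smooth $k$-admissible metrics $g_j$. Nonvanishing of the Weyl tensor is a generic condition, so we may impose it on each $g_j$. Then $[g_j]$ contains a solution by \cite[Theorem~1.2]{LN2}.

Suppose that $\max u_j$ stayed bounded along a subsequence, for some choice of solutions. The equation at a maximum point bounds $\max u_j$ from below. Proposition~\ref{prop:known}(i) and the Evans--Krylov estimates would then give a limiting solution in $[g_R]$. This contradicts Theorem~\ref{thm:main}.
\end{proof}

\end{document}
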